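\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\title[Hardy spaces for singular Radon transforms]{Hardy spaces for singular Radon transforms on the Heisenberg group and in Euclidean space: a dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Calder\'on--Zygmund, product and flag singular integrals each have a Hardy space, that is, a subspace of $L^1$ that they map into $L^1$ and whose interpolation spaces with $L^2$ are the spaces $L^p$. We determine when such a space exists for singular Radon transforms along homogeneous analytic hypersurfaces whose rotational curvature does not vanish identically, on the Heisenberg group and in Euclidean space. It exists if and only if the dilations are \emph{not} isotropic in the variables parametrizing the hypersurface.

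In the anisotropic case the singular integral and the lacunary maximal function map a multi-parameter flag Hardy space into $L^1$, and in Euclidean space the singular integral is bounded on product $H^1$ and product $BMO$. In the isotropic case no space whatever has the two properties. This case includes the Hilbert transform along the parabola and the Geller--Stein operators. In particular, the flag Hardy space theory of Han, Lu and Sawyer cannot be extended to all product kernels on the Heisenberg group.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The endpoint theory of a class of singular integrals rests on a Hardy space that matches its geometry. For Calder\'on--Zygmund operators this space is built on balls. For product operators it is the space of Gundy--Stein \cite{GuS} and Chang--Fefferman \cite{CF1}, \cite{CF2}, \cite{CF3}, built on rectangles. In both cases the operators map $H^1$ into $L^1$, and interpolation between $H^1$ and $L^2$ returns $L^p$.

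On the Heisenberg group $\mathbb H^n$ neither space fits the Marcinkiewicz multipliers of M\"uller, Ricci and Stein \cite{MRS}. Han, Lu and Sawyer \cite{HLS} took boundedness and interpolation as the test of a correct definition, and met it with \emph{flag} Hardy spaces, which use only the vertical rectangles of $\mathbb H^n$. Their theory was developed further in \cite{CCLLO}, and Lu, Shen and Zhang \cite{LSZ} built Hardy spaces for Street's multi-parameter singular integrals. In all of these theories the kernel is a sum of smooth bumps on the underlying balls or rectangles.

Singular Radon transforms are not of this kind, since their kernels live on curved submanifolds. The model examples are the Hilbert transform along the parabola \cite{SW} and the Geller--Stein operators \cite{GS}, whose kernels $K(z)\delta(t)$ live on the horizontal plane of $\mathbb H^n$. The $L^p$ theory is well understood for $p>1$ (\cite{PS}, \cite{RS1}, \cite{CNSW}), but the known endpoint estimates fall short of $L^1$. For the parabola, Christ \cite{Ch} proved that parabolic $H^1$ is mapped to $L^{1,\infty}$. Seeger and Tao \cite{ST} proved that product $H^1$ is mapped to $L^{1,2}$, and examples of Christ show that the exponent $2$ cannot be lowered. There is a weak type $L\log\log L$ estimate \cite{STW}, while weak type $(1,1)$ has recently been shown to fail \cite{W11}. The endpoint problem is discussed in \cite{BLRW}, and Han and Hu \cite{HH} have introduced modified Hardy spaces for the parabolic maximal function and examined their interpolation. These results leave open whether the obstacle lies in the spaces that have been tried or in the operators themselves.

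Our aim is to settle this question for homogeneous hypersurfaces. The answer depends only on the dilations. For example, consider on $\mathbb H^1$ the operators of convolution with
\begin{equation}\label{examples}
\text{p.v.}\,\frac{x}{(x^2+y^2)^{3/2}}\,\delta(t)\qquad\text{and}\qquad \text{p.v.}\,\frac{x}{x^4+y^2}\,\delta(t).
\end{equation}
Both kernels live on the same plane, and each is homogeneous under a group of automorphisms. We prove that the first operator has no Hardy space at all, and that the second maps a three-parameter flag Hardy space into $L^1$. As far as we know, these are the first $H^1\to L^1$ estimates for singular Radon transforms along curved hypersurfaces, and the first results that exclude every candidate for $H^1$.

Here is the mechanism. The part of the operator at length $2^k$ and central frequency $2^{-bl}$ resolves space into boxes of a certain shape, which we call \emph{cells}. It spreads a single cell along the hypersurface with no gain in $L^1$. Curvature does give a gain on any box that is much longer than a cell in \emph{two} directions. So a pair $(k,l)$ can cause trouble on an open set only where the set fits its cell in all directions but one. For anisotropic dilations, any such partial list of side lengths determines $(k,l)$, and a covering lemma sums the losses. For isotropic dilations, one long vertical tube fits the cells of arbitrarily many pairs $(k,l)$, and this obstructs interpolation.

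Part 1 contains the definitions and the results, and Part 2 the proofs.

\part{Hardy spaces for Radon transforms: definitions and results}

We begin by making the test of \cite{HLS} into a definition. Recall that $(X,L^2)_{\theta,p}$ is the real interpolation space defined by
\[
K(\tau,f;X,L^2)=\inf_{f=f_0+f_1}\big(\|f_0\|_X+\tau\|f_1\|_2\big).
\]

\begin{definition}\label{defHardy}
Let $\cT$ be a sublinear operator bounded on $L^2$. A normed space $X$, continuously embedded in $L^1$, is a \emph{Hardy space for} $\cT$ if
\begin{enumerate}
\item[(H1)] $\|f\|_1+\|\cT f\|_1\le C\|f\|_X$ for all $f\in X\cap L^2$;
\item[(H2)] $(X,L^2)_{\theta,p}=L^p$ for all $1<p<2$, where $\theta=2-2/p$.
\end{enumerate}
\end{definition}

No atoms, square functions or invariance properties are required of $X$. We address two questions.

\medskip
\textbf{Question 1:} Which singular Radon transforms have a Hardy space?

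\textbf{Question 2:} Product kernels on $\mathbb H^n$, which involve horizontal as well as vertical rectangles, are bounded on $L^p$ (\cite{RS2}, \cite{MRS}). Can flag theory be extended to them?

\section{Singular Radon transforms}

Let $\omega(z,w)=z^{T}Jw$ be a skew-symmetric form on $\R^m$, $m\ge1$, and let $G=\R^m\times\R$ with
\[
(z,t)(w,u)=(z+w,\ t+u+\omega(z,w)).
\]
This is Euclidean space if $\omega=0$, and the Heisenberg group if $\omega$ is nondegenerate. Fix exponents $0<d_i<b$ such that $d_i+d_{i'}=b$ whenever $J_{ii'}\ne0$. Then
\[
\delta_r(z,t)=(r^{d_1}z_1,\dots,r^{d_m}z_m,r^bt)
\]
is an automorphism. We also write $\delta_r$ for its action on $\R^m$. We call the dilations \emph{isotropic} if $d_1=\dots=d_m$, and \emph{anisotropic} otherwise. The anisotropic case requires $m\geq2$.

Let $\Phi$ be a real-valued analytic function on $\R^m\setminus\{0\}$ with $\Phi(\delta_rw)=r^b\Phi(w)$, and put $\gamma(w)=(w,\Phi(w))$. Our standing assumption is that the rotational curvature
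\[
\Delta(w)=\det(\Phi''(w)+J)
\]
does not vanish identically on any component of $\R^m\setminus\{0\}$. For $\nu\in C_c^\infty(\R^m\setminus\{0\})$ and $k\in\Z$ set
\[
T_k[\nu]f(x)=\int f\big(x\,\gamma(\delta_{2^k}w)^{-1}\big)\,\nu(w)\,dw .
\]
We study the operators
\[
Tf(x)=\text{p.v.}\int f\big(x\,\gamma(w)^{-1}\big)K(w)\,dw,\qquad \cM f(x)=\sup_{k\in\Z}|T_k[\nu]f(x)|.
\]
Here $\nu\not\equiv0$, and $K\not\equiv0$ is smooth away from the origin, homogeneous of degree $-\sum_{i=1}^m d_i$, and of mean value zero. A dyadic partition of unity gives $T=\sum_kT_k[\nu_K]$ with $\int\nu_K=0$. Throughout, $\cT$ denotes either $T$ or $\cM$. The Geller--Stein operators correspond to $\Phi=0$, nondegenerate $\omega$ and isotropic dilations.

\begin{theorem}\label{main}
The operator $\cT$ has a Hardy space if and only if the dilations are anisotropic.
\end{theorem}

This follows from the more precise Theorems \ref{interp}, \ref{bounded} and \ref{nogo} below.

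\section{The square function and the flag Hardy space}

We give the central variable $t$ the index $0$ and put $d_0=b$. The left-invariant vector fields are $X_0=\partial_t$ and $X_i=\partial_{z_i}+\omega(z,e_i)\partial_t$, so that $[X_{i'},X_i]=2J_{i'i}X_0$ for $i,i'\geq1$. A \emph{shape} is a vector $\beta\in(0,\infty)^{m+1}$, and its box is
\[
B(\beta)=\{(z,t):|t|<\beta_0,\ |z_i|<\beta_i\text{ for }1\le i\le m\}.
\]
A shape is \emph{admissible} if $\beta_i\beta_{i'}\le\beta_0$ whenever $J_{ii'}\ne0$. Admissible boxes play the role of the vertical rectangles of \cite{HLS}. A \emph{translate} of a box always means a left translate.

\subsection{The component functions}

Let $R(y)f(x)=f(xy)$. For a function $\phi$ on $\R$ and $n\in\Z$ put
\[
\phi^{(i)}_n=\int\phi(u)\,R\big(\exp(2^{d_in}uX_i)\big)\,du .
\]
We call $\phi$ the \emph{profile} of this operator. Fix an even $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$ and $\int\chi=1$, and let $\psi=\partial^{m+3}\chi$. Fix an even $v\in C_c^\infty(-1,1)$ that equals $1$ near $0$. Since $\widehat\chi>0$ on $[-1,1]$, we can define Schwartz functions $\widetilde\chi$ and $\widetilde\psi_i$ by
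\[
\widehat{\chi}(\xi)\,\widehat{\widetilde\chi}(\xi)=v(\xi),\qquad \widehat\psi(\xi)\,\widehat{\widetilde\psi_i}(\xi)=v(\xi)-v(2^{d_i}\xi).
\]
Let $\mathcal J=\Z^{m+1}$ if $\omega=0$. Otherwise let $\mathcal J$ consist of those $j\in\Z^{m+1}$ with $j_i\le j_0$ for all $i$. For $j\in\mathcal J$ the shape $\alpha^j=(2^{d_ij_i})_{i=0}^m$ is admissible. Define
\[
D_j=\psi^{(0)}_{j_0}E_j,\qquad E_j=\psi^{(1)}_{j_1}\cdots\psi^{(m)}_{j_m},\qquad
\widetilde D_j=(\widetilde\psi_m)^{(m)}_{j_m}\cdots(\widetilde\psi_1)^{(1)}_{j_1}(\widetilde\psi_0)^{(0)}_{j_0},
\]
with one modification: if $\omega\ne0$, $i\ge1$ and $j_i=j_0$, the $i$th profiles $\psi,\widetilde\psi_i$ are replaced by $\chi,\widetilde\chi$. The flag square function is
\[
g_F(f)(x)=\Big\{\sum_{j\in\mathcal J}\ \sup_{y\in xB(\alpha^j)}|\widetilde D_jf(y)|^2\Big\}^{1/2}.
\]

\begin{definition}
An \emph{atom} is a function $a=\sum_jD_jF_j$ such that, for some open set $\Omega$ of finite measure,
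\[
F_j=0\ \text{ outside }\{y:yB(\alpha^j)\subset\Omega\},\qquad \sum_j\|F_j\|_2^2\le|\Omega|^{-1}.
\]
The space $H^1_F$ consists of the sums $\sum\lambda_sa_s$ of atoms with $\sum|\lambda_s|<\infty$. The norm is the infimum of $\sum|\lambda_s|$.
\end{definition}

This space depends on the group and the dilations, but not on $\Phi$, $K$ or $\nu$.

\begin{theorem}\label{interp}
The space $H^1_F$ embeds in $L^1$ and satisfies {\rm(H2)}. Moreover $\|f\|_{H^1_F}\lesssim\|g_F(f)\|_1$ for $f\in L^2$.
\end{theorem}

\subsection{Boundedness of singular Radon transforms}

\begin{theorem}\label{bounded}
If the dilations are anisotropic, then $\|\cT f\|_1\lesssim\|f\|_{H^1_F}$ for all $f\in H^1_F\cap L^2$.
\end{theorem}

This applies to the second kernel in (\ref{examples}), with $(d_1,d_2,b)=(1,2,3)$. In Euclidean space it gives a statement about classical spaces.

\begin{corollary}\label{product}
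If $\omega=0$ and the dilations are anisotropic, then $\cM$ maps the product Hardy space $H^1(\R\times\dots\times\R)$ into $L^1$, and $T$ is bounded on this space and on product $BMO$.
\end{corollary}

Examples in $\R^3$ are $\Phi(w)=w_1w_2$ with $(d_1,d_2,b)=(1,2,3)$, and $\Phi(w)=w_1^2+w_2^4$ with $(d_1,d_2,b)=(2,1,4)$. Thus the Lorentz space $L^{1,2}$, which is sharp for plane curves \cite{ST}, can be replaced by $L^1$ for these surfaces.

\subsection{Failure of the Calder\'on--Zygmund decomposition}

\begin{theorem}\label{nogo}
Let the dilations be isotropic, $1<p<2$ and $\theta=2-2/p$. There is $c>0$ with the following property. For every $N\geq1$ there are $\tau>0$ and a nonzero $f\in L^1\cap L^2$ such that
\[
\|f_0\|_1+\|\cT f_0\|_1+\tau\|f_1\|_2\ \ge\ c\,N^{\frac1p-\frac12}\,\tau^\theta\|f\|_p
\]
whenever $f=f_0+f_1$ with $f_0,f_1\in L^2$. Hence, if $X$ satisfies {\rm(H1)}, then $L^p$ does not embed even in $(X,L^2)_{\theta,\infty}$, for any $1<p<2$.
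\end{theorem}

The last statement follows because $f_0=f-f_1$ lies in $X\cap L^2$ in every decomposition that enters $K(\tau,f;X,L^2)$.

\begin{corollary}\label{nogocor}
There is no Hardy space for
\begin{enumerate}
\item any nonzero Geller--Stein operator, and hence none for the class of product kernels on $\mathbb H^n=\mathbb C^n\times\R$;
\item the Hilbert transform along the curve $(w,w^{a_2},\dots,w^{a_n})$ in $\R^n$, where $n\ge2$ and $1<a_2<\dots<a_n$ are integers.
\end{enumerate}
\end{corollary}

Part (1) answers Question 2 in the negative, since $K(z)\delta(t)$ is a product kernel.

\begin{remark}
Theorem \ref{nogo} also excludes an $H^r$ theory with $r<1$. Suppose that a quasi-Banach space $X$ satisfies (H1) with $L^r$ in place of $L^1$, and interpolates with $L^2$ to give $L^p$ for the same $\theta$ as $L^r$ does. Choose $\theta_1$ with $(L^r,L^2)_{\theta_1,1}=L^1$. Then $(X,L^2)_{\theta_1,1}$ satisfies (H1), and it interpolates with $L^2$ to give $L^p$ by reiteration \cite{BL}. This contradicts Theorem \ref{nogo}.
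\end{remark}

\begin{remark}
We do not classify hypersurfaces with $\Delta\equiv0$, nor submanifolds of higher codimension apart from the curves above. For $\omega\ne0$ we prove boundedness from $H^1_F$ to $L^1$, but not on $H^1_F$.
\end{remark}

\part{Proofs of results}

The proofs are arranged as follows.
\begin{enumerate}
\item Section \ref{sprelim} collects the geometric facts and the $L^2$ estimates.
\item Section \ref{sCZ} proves Theorem \ref{interp}.
\item Section \ref{sCarleson} proves a covering lemma and a Carleson estimate. This is the heart of the positive result, and the only place where anisotropy is used in an essential way.
\item Section \ref{sbounded} proves Theorem \ref{bounded} and Corollary \ref{product}.
\item Section \ref{scounter} proves Theorem \ref{nogo} and Corollary \ref{nogocor}.
\end{enumerate}
Constants may depend on $\omega$, the exponents, $\Phi$ and the fixed kernels and profiles. The letter $\varepsilon$ denotes positive constants. We write $\langle f,\varphi\rangle=\int f\varphi$, and a star denotes the transpose.

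\section{Boxes and $L^2$ estimates}\label{sprelim}

\subsection{The strong maximal function}

For admissible $\beta$ we have $B(\beta)^{-1}=B(\beta)$ and $B(\beta)B(\beta)\subset B(C\beta)$. Let $M_Ff(x)$ be the supremum of the averages of $|f|$ over $xB(\beta)$, with $\beta$ admissible. Every point of $B(\beta)$ has the form $\exp(u_0X_0)\cdots\exp(u_mX_m)$ with $|u_i|\lesssim\beta_i$, and these coordinates preserve measure. Hence $M_F$ is dominated by a composition of one-dimensional maximal functions along the $X_i$. So it is bounded on $L^p(\ell^2)$ for $1<p<\infty$.

Fix a constant $A$ that exceeds all the structural constants in the inclusions and volume comparisons of boxes below. For an open set $E$ of finite measure put $E^+=\{M_F\mathbf 1_E>c\}$. Then $E\subset E^+$ and $|E^+|\lesssim|E|$. We choose $c$ so small that, for admissible $\beta$,
\begin{equation}\label{enlarge}
|E\cap xB(A\beta)|\ge A^{-1}|B(\beta)|\quad\Longrightarrow\quad xB(A\beta)\subset E^+ .
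\end{equation}
We write $\Omega_1=\Omega^+$, $\Omega_2=\Omega_1^+$ and $\Omega_3=\Omega_2^+$. For $r\in\R$ we use the balls $B_r=\delta_{2^r}B(1,\dots,1)$, and we put
\[
\rho_E(y)=\sup\{r:yB_r\subset E\}.
\]

Let $U$ be a union of translates of $B(\beta)$, with $\beta$ admissible. For $y\in U$ the box $yB(A\beta)$ contains one of these translates. So Fubini's theorem gives, for $h\ge0$,
\begin{equation}\label{fubini1}
\int_Uh\le|U|\ \sup_x\frac1{|B(\beta)|}\int_{xB(A\beta)}h .
\end{equation}
In the same way,
\begin{equation}\label{fubini2}
|U|\lesssim|Z|\quad\text{if at least half of each of the translates lies in }Z.
\end{equation}

\subsection{Oscillatory integrals}

The Fourier transform in $t$ decomposes $T_k[\nu]^*$ into the operators
\[
S_k^\lambda[\nu]h(z)=\int h(z+\delta_{2^k}w)\,e^{i\lambda(\Phi(\delta_{2^k}w)+\omega(z,\delta_{2^k}w))}\nu(w)\,dw
\]
on $L^2(\R^m)$. By scaling, $S_k^\lambda$ is unitarily equivalent to $S_0^{2^{bk}\lambda}$. The next lemma uses the standard arguments of H\"ormander \cite{Ho} and Ricci--Stein \cite{RS1}.

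\begin{lemma}\label{L2}
Let $\nu\in C_c^\infty(\R^m\setminus\{0\})$.
\begin{enumerate}
\item For $0<\tau\le1$ we can write $\nu=\nu_\tau+\nu_\tau'$, with supports in that of $\nu$, so that $\|\nu'_\tau\|_1\lesssim\tau^\varepsilon$ and $\|S_0^\lambda[\nu_\tau]\|\lesssim\tau^{-C}|\lambda|^{-m/2}$.
\item If $|\widehat\phi(\xi)|\lesssim\min(|\xi|,|\xi|^{-1})$ and $q\ge0$, then
\[
\sum_{l\in\Z}\|T_{l+q}[\nu]\phi_l^{(0)}f\|_2^2\lesssim2^{-\varepsilon q}\|f\|_2^2 ,
\]
and the same holds for the transposed operators.
\item The operators $T$ and $\cM$ are bounded on $L^2$, and $\sum_kT_k[\nu_K]$ converges strongly to $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Split $\nu$ by a partition of unity into $O(\tau^{-m})$ pieces supported in balls of radius $c\tau$. Let $\nu_\tau$ be the sum of the pieces whose support contains a point $w_*$ with $|\Delta(w_*)|\ge\tau$. Since $\Delta$ is analytic and not locally zero, the part of $\operatorname{supp}\nu$ where $|\Delta|<\tau$ has measure $O(\tau^\varepsilon)$. This bounds $\nu_\tau'$.

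Let $S$ be the operator defined by one piece of $\nu_\tau$. The kernel of $S$ times its adjoint is an integral in $y$ with phase
\[
\lambda\big[\Phi(y-z)-\Phi(y-z')+\omega(z-z',y)\big].
\]
The $y$-gradient of the bracket is $-(\Phi''(w_*)+J)(z-z')+O(c\tau|z-z'|)$. Its length is $\gtrsim\tau|z-z'|$ if $c$ is small, and the higher $y$-derivatives are $O(|z-z'|)$. Integration by parts bounds the kernel by $C\tau^{-C}(1+|\lambda||z-z'|)^{-m-1}$, and Schur's test gives (1).

(2) Optimizing $\tau$ gives $\|S_k^\lambda[\nu]\|\lesssim(2^{bk}|\lambda|)^{-\varepsilon}$, where we may take $\varepsilon\le\frac12$. Now use Plancherel's theorem and $\sum_l|\widehat\phi(2^{bl}\lambda)|^2(2^{bl}|\lambda|)^{-2\varepsilon}\lesssim1$.

(3) The kernel of $T_k[\nu]\chi_k^{(0)}$ is $O(|B_k|^{-1})$ and is supported in $B_{k+C}$. Therefore $|T_k[\nu]\chi^{(0)}_kf|\lesssim M_Ff$. Writing $I-\chi_k^{(0)}=\sum_{q\ge1}(\chi^{(0)}_{k-q}-\chi^{(0)}_{k-q+1})$ and using (2), we obtain the bound for $\cM$.

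For $T$ we must bound the partial sums of $\sum_kS_k^\lambda[\nu_K]$, and we may assume $1\le|\lambda|<2^b$. The terms with $k>0$ have summable norms. For the terms with $k\le0$, localize $z$ to a unit cube with center $z_0$, and remove the factor $e^{i\lambda\omega(z_0,w)}$ by conjugating with a character. The remaining exponential is $1+O(|w|^\varepsilon)$. So we are left with a truncated Calder\'on--Zygmund convolution on $\R^m$ and an operator dominated by an integrable kernel. Convergence holds on test functions, by cancellation as $k\to-\infty$ and by Plancherel's theorem as $k\to\infty$.
\end{proof}

\section{Calder\'on--Zygmund decomposition and interpolation}\label{sCZ}

We follow the atomic decomposition of Chang and Fefferman \cite{CF1}, \cite{CF2}, and compare $K$-functionals as in \cite{JT}.

The operators $\phi^{(i)}_n$ are one-dimensional convolutions on the cosets of $\exp(\R X_i)$. If $\phi$ has mean zero, then $\|\sum_n\phi_n^{(i)}h_n\|_2^2\lesssim\sum_n\|h_n\|_2^2$, and the same is true if one further term with an arbitrary profile is added. Applying this to one factor at a time gives
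\begin{equation}\label{bessel}
\Big\|\sum_jD_jF_j\Big\|_2^2\lesssim\sum_j\|F_j\|_2^2,\qquad
\Big\|\sum_{j:j_0=l}E_jF_j\Big\|_2^2\lesssim\sum_{j:j_0=l}\|F_j\|_2^2 .
\end{equation}
By (\ref{enlarge}), an atom associated with $\Omega$ vanishes outside $\Omega_1$. Hence $\|a\|_2\lesssim|\Omega|^{-1/2}$ and $\|a\|_1\lesssim1$, so $H^1_F$ is a Banach space embedded in $L^1$.

\begin{lemma}\label{square}
For $1<p\le2$ we have $\|g_F(f)\|_p\lesssim\|f\|_p$. For $f\in L^2$ we have $f=\sum_jD_j\widetilde D_jf$.
\end{lemma}

\begin{proof}
Put $Y_i=\alpha^j_iX_i$. Rescale $xB(\alpha^j)$ to the unit box. By admissibility the $Y_i$ become a frame with uniformly smooth coefficients and determinant one. The Sobolev inequality gives
\[
\sup_{xB(\alpha^j)}|\widetilde D_jf|\lesssim\sum_YM_F(Y\widetilde D_jf)(x),
\]
where $Y$ runs over the products of at most $m+2$ of the $Y_i$.

Move each $Y_i$ to the right until it meets the $i$th factor of $\widetilde D_j$. Passing the $i'$th factor produces one further term, in which that profile is multiplied by $u$ and $Y_i$ is replaced by a bounded multiple of $Y_0$. So $Y\widetilde D_j$ is a bounded combination of operators of the same form as $\widetilde D_j$, whose profiles have the same Fourier supports. The first claim now follows from the $L^p(\ell^2)$ bound for $M_F$ and $m+1$ applications of the $\ell^2$-valued Littlewood--Paley inequality on the line. The terms with $j_i=j_0$ are controlled by the one-dimensional vector-valued maximal inequality.

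For the reproducing formula, sum first in $j_m$, then in $j_{m-1}$, and so on, and finally in $j_0$. Each sum telescopes to the identity. The series converges unconditionally by (\ref{bessel}) and the case $p=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{interp}]
Let $f\in L^2$, $g=g_F(f)$, $F_j=\widetilde D_jf$, and $O_s=\{g>2^s\}$ for $s\in\Z$. If $F_j(y)\ne0$, there is a largest $s=s(j,y)$ such that more than half of $yB(\alpha^j)$ lies in $O_s$. Then $yB(\alpha^j)\subset O_s^+$, and at least half of this box lies outside $O_{s+1}$. Put $F_j^s=F_j\mathbf 1_{\{s(j,\cdot)=s\}}$ and $f_s=\sum_jD_jF_j^s$. By Fubini's theorem,
\[
\sum_j\|F_j^s\|_2^2\le2\int_{O_s^+\setminus O_{s+1}}g^2\lesssim4^s|O_s| .
\]
Thus $\|f_s\|_{H^1_F}\lesssim2^s|O_s|$. Summing in $s$ gives $\|f\|_{H^1_F}\lesssim\|g\|_1$.

Now let $\lambda>0$, and choose $S$ with $\lambda\le2^S<2\lambda$. For fixed $j$ the $F_j^s$ are disjointly supported. Hence
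\[
\Big\|\sum_{s>S}f_s\Big\|_{H^1_F}\lesssim\|(g-\lambda)_+\|_1,\qquad
\Big\|\sum_{s\le S}f_s\Big\|_2^2\lesssim\sum_{s\le S}4^s|O_s|\lesssim\|\min(g,\lambda)\|_2^2 .
\]
The $K$-functional of $g$ for the couple $(L^1,L^2)$ is computed by such truncations, so
\[
K(\tau,f;H^1_F,L^2)\lesssim K(\tau,g;L^1,L^2).
\]
By Lemma \ref{square} and density, $L^p\subset(H^1_F,L^2)_{\theta,p}$. The opposite inclusion holds because $H^1_F\subset L^1$.
\end{proof}

\section{A covering lemma and a Carleson estimate}\label{sCarleson}

In this section and the next the dilations are anisotropic. Put $\kappa=\min_{i\ge1}(b-d_i)>0$. For a pair of integers $\sigma=(k,l)$ with $q=q(\sigma)=k-l\ge0$, the \emph{cell} is the shape
\begin{equation}\label{cell}
\alpha_i(\sigma)=2^{bl-(b-d_i)k}=2^{d_il-(b-d_i)q},\qquad 0\le i\le m.
\end{equation}
Let $\bn\in\R^{m+1}$ with $n_0\ge0$, and put $\alpha_i(\sigma,\bn)=2^{n_i}\alpha_i(\sigma)$. We use this shape only when $\max_in_i\le\kappa q$. In that case
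\[
\alpha_i(\sigma,\bn)\le2^{d_il}\quad(i\ge1),\qquad 2^{bl}\le\alpha_0(\sigma,\bn)\le2^{bk}.
\]
So the shape is admissible, and its box lies in $B_k$. Let $n'$ be the second largest entry of $\bn$, counted with multiplicity. Define $\mu(\bn)=n'$ if $n'>0$ and all entries are at least $-n'/(2m)$. Otherwise put $\mu(\bn)=0$.

A \emph{test sequence} is a sequence $(\varphi_k)$ of compactly supported functions such that either $\varphi_k=\varphi$ for all $k$ with $|\varphi|\le1$, or $\sum_k|\varphi_k|\le1$. Fix a test sequence, a function $\nu\in C_c^\infty(\R^m\setminus\{0\})$, and $\phi\in\{\psi,\psi'\}$. Define
\[
c_\sigma=\big(T_k[\nu]\phi_l^{(0)}\big)^*\varphi_k .
\]
These functions are uniformly bounded, and $c_\sigma(y)$ depends only on the values of $\varphi_k$ in $yB_{k+C}$.

\subsection{The gain from two long directions}

\begin{lemma}\label{plate}
If $U$ is a union of translates of $B(\alpha(\sigma,\bn))$, then
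\[
\int_U|c_\sigma|^2\lesssim2^{-\varepsilon\mu(\bn)}|U| .
\]
\end{lemma}

\begin{proof}
We may assume that $\mu=\mu(\bn)>0$, and by scaling that $k=0$. Then all sides of the cell equal $\delta=2^{-bq}$. Put $L=2^\mu$, so that $L\delta\le1$.

Replace the two largest entries of $\bn$ by $\mu$, and every other entry $n_i$ by $\min(n_i,0)$. This gives an admissible shape $\beta\le\alpha(\sigma,\bn)$ with
\[
\beta_i\le L\delta,\qquad |B(\beta)|\gtrsim L^{3/2}\delta^{m+1}.
\]
The set $UB(\beta)$ contains $U$, is a union of translates of $B(\beta)$, and lies in $U^+$. By (\ref{fubini1}) and left invariance, it is enough to bound the average of $|c_\sigma|^2$ over $B(A\beta)$.

On this box $c_\sigma$ depends only on the values of $\varphi_0$ in the Euclidean $CL\delta$-neighborhood of $\gamma(\operatorname{supp}\nu)$. This neighborhood has measure $O(L\delta)$. Split $\nu=\nu_\tau+\nu'_\tau$ as in Lemma \ref{L2}. The contribution of $\nu_\tau'$ to $c_\sigma$ is $O(\tau^\varepsilon)$ pointwise. Since $|\widehat\phi(\xi)|\lesssim|\xi|^{m/2}$, the operator $T_0[\nu_\tau]\phi_l^{(0)}$ has norm $O(\tau^{-C}\delta^{m/2})$ on $L^2$. So the average is at most a constant times
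\[
\tau^{2\varepsilon}+\frac{\tau^{-2C}\delta^m\cdot L\delta}{L^{3/2}\delta^{m+1}}=\tau^{2\varepsilon}+\tau^{-2C}L^{-1/2}.
\]
Take $\tau=L^{-1/(8C)}$.
\end{proof}

\subsection{A covering lemma of Journ\'e type}

The next lemma is in the spirit of Journ\'e \cite{J} and Pipher \cite{P}; see \cite{CLPW} for flag versions of their results. It differs from these in allowing one direction of arbitrary length.

Let $\Omega$ be open and of finite measure. For $s=1,2$ put
\[
\ell_i^s(y)=\sup\{r>0:y\exp(uX_i)\in\Omega_s\text{ for }|u|<r\},
\]
with $\ell_i^s(y)=0$ if $y\notin\Omega_s$. Let $\beta\le\widehat\beta$ be shapes such that every shape obtained by replacing some entries of $\beta$ by those of $\widehat\beta$ is admissible. If $R=xB(\beta)$, we write $R^i$ and $R^{ii'}$ for the boxes with the same center $x$ in which the indicated entries have been replaced. Let $Z(\beta,\widehat\beta)$ be the set of $y\in\Omega_2$ such that, for some $s\in\{1,2\}$,
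\begin{equation}\label{Zdef}
\beta_i\le\ell_i^s(y)<\widehat\beta_i\quad\text{for all indices $i$ with at most one exception.}
\end{equation}

\begin{lemma}\label{cover}
Call a translate $R\subset\Omega$ of $B(\beta)$ \emph{extendable} if $R^{ii'}\subset\Omega_3$ for some $i\ne i'$. The union of the translates $R\subset\Omega$ that are not extendable has measure $O(|Z(\beta,\widehat\beta)|)$.
\end{lemma}

\begin{proof}
Let $P$ be $R$ or one of the $R^{i'}$, and let $i$ be a direction in which $P$ has not been enlarged. Say that $P$ is \emph{$(i,s)$-long} if the set $Y=\{y\in P:\ell_i^s(y)\ge\widehat\beta_i\}$ has measure at least $|P|/(2m+2)$. We claim that in this case the $A$-fold dilate $AP^i$ lies in $\Omega_{s+1}$. Indeed, an integral curve of $X_i$ spends time at most $2\beta_i$ in $P$, so
\[
2\widehat\beta_i|Y|=\int_Y\int_{|u|<\widehat\beta_i}\mathbf 1_{\Omega_s}(y\exp uX_i)\,du\,dy\le2\beta_i\,|\Omega_s\cap AP^i| .
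\]
The claim follows from (\ref{enlarge}).

Now let $R\subset\Omega$ be not extendable. Since $AR\subset\Omega_1$, we have $\ell_i^1\ge\beta_i$ on $R$ for all $i$. If $R$ is not $(i,1)$-long for any $i$, then half of $R$ lies in $Z(\beta,\widehat\beta)$.

Otherwise $AR^i\subset\Omega_2$ for some $i$, and so $\ell_{i'}^2\ge\beta_{i'}$ on $R^i$ for all $i'$. The box $R^i$ is not $(i',2)$-long for any $i'\ne i$, since that would give $R^{ii'}\subset\Omega_3$. Hence half of $R^i$ lies in $Z(\beta,\widehat\beta)$.

It remains to apply (\ref{fubini2}) to each of the $m+2$ shapes that have occurred.
\end{proof}

\subsection{The Carleson estimate}

Let $U(\sigma,\bn,\Omega)$ be the union of all translates of $B(\alpha(\sigma,\bn))$ that lie in $\Omega$, and put
\[
\Gamma(\bn,\Omega)=\sum_{\sigma:\ \kappa q(\sigma)\ge\max_i n_i}\ \int_{U(\sigma,\bn,\Omega)}|c_\sigma|^2 .
\]

\begin{proposition}\label{carleson}
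Let $N=\max(1,|n_0|,\dots,|n_m|)$. Then
\[
\Gamma(\bn,\Omega)\lesssim N^2\,2^{-\varepsilon\mu(\bn)}\,|\Omega| .
\]
\end{proposition}

\begin{proof}
We may restrict all sums to a fixed finite set of pairs $\sigma$. Put $N'=2mN$. We shall prove that
\begin{equation}\label{recursion}
\Gamma(\bn,\Omega)\le CN^22^{-\varepsilon\mu(\bn)}|\Omega|+\sum_{\bn'}\Gamma(\bn',\Omega_3),
\end{equation}
where $\bn'$ runs over the vectors obtained from $\bn$ by replacing two entries by $N'$.

Assume this for the moment. Each $\bn'$ has $\mu(\bn')=N'=\max_i|n'_i|$. The iteration of (\ref{recursion}) terminates because the set of pairs is finite, and it gives
\[
\Gamma(\bn,\Omega)\lesssim N^2|\Omega|\Big(2^{-\varepsilon\mu(\bn)}+\sum_{s\ge1}C^s\,2^{-\varepsilon(2m)^sN}\Big).
\]
Since $\mu(\bn)\le N$, the proposition follows. To prove (\ref{recursion}) we divide the pairs $\sigma$ into two groups.

\medskip
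\textbf{Case 1:} $\kappa q(\sigma)\ge N'$. Apply Lemma \ref{cover} with $\beta=\alpha(\sigma,\bn)$ and $\widehat\beta=2^{N'}\alpha(\sigma)$, and write $Z_\sigma=Z(\beta,\widehat\beta)$. The extendable boxes are covered by the sets $U(\sigma,\bn',\Omega_3)$, which gives the last term in (\ref{recursion}). By Lemmas \ref{plate} and \ref{cover}, the other boxes contribute $O(2^{-\varepsilon\mu(\bn)}\sum_\sigma|Z_\sigma|)$.

We claim that a point $y\in\Omega_2$ belongs to $O(N^2)$ of the sets $Z_\sigma$. Fix $s$ and the exceptional index in (\ref{Zdef}). Among the other $m$ indices there are two with different exponents $d_i$. This is because $d_0=b$ differs from all the other exponents, and $d_1,\dots,d_m$ are not all equal. For these two indices, (\ref{cell}) and (\ref{Zdef}) give
\[
bl-(b-d_i)k=\log_2\ell_i^s(y)+O(N).
\]
The two linear forms on the left are independent, so there are $O(N^2)$ possible pairs $(k,l)$. This proves the claim, and so $\sum_\sigma|Z_\sigma|\lesssim N^2|\Omega|$.

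\medskip
\textbf{Case 2:} $\kappa q(\sigma)<N'$. There are $O(N)$ such values of $q$. Fix one, so that $\sigma=(l+q,l)$. Call a translate $R\subset\Omega$ of $B(\alpha(\sigma,\bn))$ \emph{interior} if $RB_{k+C}\subset\Omega_1$, where $C$ is the constant in the locality statement for $c_\sigma$.

On interior boxes we may replace $\varphi_k$ by $\mathbf 1_{\Omega_1}\varphi_k$. By Lemma \ref{L2}(2), their contribution is at most
\[
\sum_l\big\|(T_{l+q}[\nu]\phi_l^{(0)})^*(\mathbf 1_{\Omega_1}\varphi_{l+q})\big\|_2^2\lesssim2^{-\varepsilon q}|\Omega_1| .
\]
If all $\varphi_k$ are equal, this is the square function bound. If $\sum|\varphi_k|\le1$, it follows from the bound for each single operator. Note that $\kappa q\ge\mu(\bn)$.

If $R$ is not interior and $y\in R$, then $\rho_{\Omega_1}(y)\le l+q+C'$, because $B(\alpha(\sigma,\bn))\subset B_k$. On the other hand, $yB(\alpha(\sigma,\bn))\subset\Omega_1$ gives $\rho_{\Omega_1}(y)\ge l-C'N$. So a given $y$ lies in such a box for only $O(N)$ values of $l$. By Lemma \ref{plate}, these boxes contribute $O(N2^{-\varepsilon\mu(\bn)}|\Omega|)$. Summing over $q$ completes the proof of (\ref{recursion}).
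\end{proof}

\section{Boundedness of singular Radon transforms}\label{sbounded}

We first record how the cancellation of $D_j$ is used. Write $l=j_0$. Put $a_i(k,l)=2^{d_ik}$ if $k\le l$, and $a_i(k,l)=\alpha_i(k,l)$ if $k>l$.

\begin{lemma}\label{parts}
Suppose that $i\ge1$ and that the $i$th profile of $E_j$ is $\psi$. Then $T_k[\nu]D_j$ is a sum of at most $m+2$ terms of the form
\[
c\ \frac{\alpha_i^j}{a_i(k,l)}\ T_k[\nu']\,\phi_l^{(0)}E_j',\qquad |c|\lesssim1,\quad\phi\in\{\psi,\psi'\}.
\]
Here $\nu'$ belongs to a fixed finite subset of $C_c^\infty(\R^m\setminus\{0\})$. The operator $E'_j$ is obtained from $E_j$ by replacing the $i$th profile by its primitive, and possibly multiplying one other profile by $u$.
\end{lemma}

\begin{proof}
The $i$th factor of $E_j$ is $-\alpha_i^jX_i$ times the factor whose profile is the primitive of $\psi$. Move $X_i$ to the left, using
\[
R(\exp uX_{i'})X_i=(X_i+2J_{i'i}uX_0)R(\exp uX_{i'}).
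\]
Next, let $h_i(w)=\partial_i\Phi(w)+\omega(w,e_i)$, which is homogeneous of degree $b-d_i$. The group law gives
\[
\partial_{w_i}R(\gamma(w)^{-1})=-R(\gamma(w)^{-1})\big(X_i+h_i(w)X_0\big).
\]
An integration by parts therefore yields
\[
T_k[\nu]X_i=2^{-d_ik}T_k[\partial_i\nu]-2^{(b-d_i)k}T_k[h_i\nu]X_0 .
\]
Finally, $X_0$ is central and $X_0\psi_l^{(0)}=-2^{-bl}(\psi')_l^{(0)}$. The resulting coefficients are bounded multiples of $\alpha_i^j$ times
\[
2^{-d_ik},\qquad 2^{(b-d_i)k-bl},\qquad\text{or}\qquad \alpha^j_{i'}2^{-bl}\ \text{ with }J_{i'i}\ne0 .
\]
The last quantity is at most $2^{-d_il}$, because $j_{i'}\le l$ and $d_{i'}=b-d_i$. So all three are at most $1/a_i(k,l)$.
\end{proof}

The primitive of $\psi$ and the function $u\psi(u)$ have mean zero and compact support. Hence the operators $E_j'$ and $\phi_l^{(0)}E_j'$ satisfy (\ref{bessel}). In what follows we treat each index $i$ and each of the terms in Lemma \ref{parts} separately.

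\begin{proof}[Proof of Theorem \ref{bounded}]
It suffices to show that $\|\cT a\|_1\lesssim1$ for atoms $a$. Indeed, the $T_k[\nu]$ are bounded on $L^1$, and $T^*\varphi$ is bounded for $\varphi\in C_c^\infty$. So if $f=\sum\lambda_sa_s$ lies in $L^2$, then $\cM f\le\sum|\lambda_s|\cM a_s$, and $Tf=\sum\lambda_sTa_s$ as distributions.

Let $a=\sum D_jF_j$ be associated with $\Omega$. By $L^2$ continuity and Fatou's lemma we may assume that the sum is finite. By the Cauchy--Schwarz inequality and Lemma \ref{L2}, $\|\cT a\|_{L^1(\Omega_1)}\lesssim1$. By duality, it remains to prove that
\begin{equation}\label{goal}
\Big|\sum_{k,j}\langle T_k[\nu]D_jF_j,\varphi_k\rangle\Big|\lesssim1
\end{equation}
for test sequences that vanish on $\Omega_1$, with $k$ in any finite set. Here $\nu=\nu_K$ in the case of $T$. By (\ref{enlarge}), each of $D_jF_j$, $E_jF_j$, $E_j'F_j$ and $\phi^{(0)}_{l}E_j'F_j$ vanishes outside
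\begin{equation}\label{support}
\{y:yB(\alpha^j)\subset\Omega_1\}.
\end{equation}
We split (\ref{goal}) into three parts.

\medskip
\textbf{Part 1:} $k\le j_0$. Let $r(j)=\min_{0\le i\le m}j_i$, so that $B_{r(j)}\subset B(\alpha^j)$. If $k\le r(j)$, then $T_k[\nu]D_jF_j$ vanishes outside $\Omega_1$ and contributes nothing.

So let $k=r(j)+n\le j_0$ with $n\ge1$. Then $r(j)=j_i<j_0$ for some $i\ge1$, and Lemma \ref{parts} gains a factor $2^{-d_in}$. Fix $n$ and collect the terms with $r(j)=r$. We obtain sums of the form
\[
2^{-d_in}\sum_r\langle G_r,T_{r+n}[\nu']^*\varphi_{r+n}\rangle,\qquad\sum_r\|G_r\|_2^2\lesssim|\Omega|^{-1},
\]
where the last bound comes from (\ref{bessel}). By (\ref{support}), $G_r(y)=0$ unless $\rho_{\Omega_1}(y)\ge r$. The function $T_{r+n}[\nu']^*\varphi_{r+n}$ is bounded, and it vanishes at $y$ unless $\rho_{\Omega_1}(y)\le r+n+C$. The sets $\{r\le\rho_{\Omega_1}\le r+n+C\}$ have total measure $O(n|\Omega|)$. By the Cauchy--Schwarz inequality the sum is $O(2^{-d_in}n^{1/2})$, which is summable in $n$.

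\medskip
For the remaining terms, $k>l=j_0$. The sides $\alpha_i(k,l)$, $i\geq1$, decrease as $k$ increases. Let $k(j)$ be the least $k\ge l$ such that $\alpha(k,l)\le\alpha^j$.

\medskip
\textbf{Part 2:} $k>l$ and $k=k(j)+n$ with $n\ge0$. Fix $n$. For $\sigma=(k,l)$, let $G_\sigma$ be the sum of the $E_jF_j$ with $j_0=l$ and $k(j)=k-n$. Each $j$ occurs for at most one $\sigma$, so $\sum_\sigma\|G_\sigma\|_2^2\lesssim|\Omega|^{-1}$ by (\ref{bessel}). Put $\bn=(0,\kappa n,\dots,\kappa n)$. We have $n\le q(\sigma)$ and
\[
\alpha(\sigma,\bn)\le\alpha(k(j),l)\le\alpha^j .
\]
By (\ref{support}), $G_\sigma$ vanishes outside $U(\sigma,\bn,\Omega_1)$. Since $m\ge2$, we have $\mu(\bn)=\kappa n$. Proposition \ref{carleson} now gives
\[
\sum_\sigma|\langle G_\sigma,c_\sigma\rangle|\lesssim|\Omega|^{-1/2}\,\Gamma(\bn,\Omega_1)^{1/2}\lesssim(1+n)2^{-\varepsilon n}.
\]

\medskip
\textbf{Part 3:} $l<k=k(j)-n$ with $n\ge1$. By the minimality of $k(j)$, there is $i\ge1$ with
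\[
\alpha^j_i<\alpha_i(k(j)-1,l)\le2^{-\kappa(n-1)}\alpha_i(k,l)\le 2^{d_il}.
\]
Thus $j_i<j_0$, and Lemma \ref{parts} gains a factor $O(2^{-\kappa n})$. Collect the terms $cE_j'F_j$ into functions $G_\sigma$ as in Part 2. This time put $\bn=(0,-bn,\dots,-bn)$. Again $\alpha(\sigma,\bn)\le\alpha(k(j),l)\le\alpha^j$, so $G_\sigma$ vanishes outside $U(\sigma,\bn,\Omega_1)$. Proposition \ref{carleson}, applied with $\nu'$ and $\phi$, bounds the contribution by $O(n2^{-\kappa n})$.

\medskip
Summing in $n$ proves (\ref{goal}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{product}]
When $\omega=0$, $g_F$ is a Peetre version of the product Littlewood--Paley square function, and its $L^1$ norm is controlled by the product $H^1$ norm. By Theorems \ref{interp} and \ref{bounded}, $T$ and $\cM$ map product $H^1$ into $L^1$. The product $H^1$ norm of $f$ is equivalent to the sum of the $L^1$ norms of $f$ and its iterated Hilbert transforms in the coordinate directions (\cite{GuS}, \cite{CF3}). These transforms preserve product $H^1$ and commute with $T$, so $T$ is bounded on product $H^1$. The transpose of $T$ is an operator of the same kind, defined by $-\Phi(-w)$ and $K(-w)$. The $BMO$ bound follows by duality.
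\end{proof}

\section{A counterexample for isotropic dilations}\label{scounter}

Let $d_1=\dots=d_m=d$ and $a=b/d>1$. Then $\Phi$ and $K$ are homogeneous in the ordinary sense, of degrees $a$ and $-m$. If $\omega\ne0$, then $a=2$.

Our function $f$ superposes many frequencies on one tube, as in Christ's examples for product $H^1$ mentioned in \cite{ST}. The new point is that it can be tested against a bounded function $\varphi$ for which $T^*\varphi$ is, up to a bounded error, concentrated on the same tube. This makes the example stable under perturbations that are small in $L^2$.

We give the proof for $T$ and indicate the change needed for $\cM$. Choose $w_0\ne0$ with $K(w_0)\ne0$ and $\Delta(w_0)\ne0$. Let $c_0$ be small, and choose $\eta\in C_c^\infty$, supported in $\{|w-w_0|<c_0\}$, with $I=\int\eta K\ne0$. For $\Lambda\ge\frac12$ put
\[
V(\zeta,\Lambda)=\text{p.v.}\int\eta(\zeta+w)e^{-i\Lambda\Psi(\zeta,w)}K(w)\,dw,
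\]
where $\Psi(\zeta,w)=\Phi(\zeta+w)-\Phi(w)-\omega(\zeta,w)$.

\begin{lemma}\label{V}
There is $c_1>0$ such that, uniformly in $\Lambda$,
\begin{enumerate}
\item $|V(\zeta,\Lambda)|\lesssim(1+\Lambda|\zeta|)^{-m}$ and $|V(\zeta,\Lambda)-I|\lesssim\Lambda|\zeta|$ for $|\zeta|\le c_1$;
\item $|V(\zeta,\Lambda)|\lesssim(1+|\zeta|)^{-m}$ for all $\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\zeta$, the point $w$ stays near $w_0$. There $\Psi$ and all its $w$-derivatives are $O(|\zeta|)$, and
\[
\nabla_w\Psi=(\Phi''(w)+J)\zeta+O(|\zeta|^2)
\]
has length $\gtrsim|\zeta|$. This gives (1), by integration by parts.

Estimate (2) is immediate when $|\zeta-w_0|\ge2c_0$, since then $|w|\ge c_0$ in the integral. In the remaining case $|w|\le3c_0$, and
\[
\nabla_w\Psi=\nabla\Phi(\zeta+w)+J\zeta-\nabla\Phi(w)
\]
is close to $\nabla\Phi(w_0)+Jw_0$. By Euler's identity this vector equals $(a-1)^{-1}(\Phi''(w_0)+J)w_0$, which is nonzero. Also $|\nabla_w^2\Psi|\lesssim|w|^{-1}$. So the dyadic piece $|w|\approx r$ of the integral is $O((\Lambda r)^{-1})$ by one integration by parts. It is $O(\Lambda r)$ by the cancellation of $K$. The sum over dyadic $r$ is bounded.
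\end{proof}

\begin{proof}[Proof of Theorem \ref{nogo}]
Fix a function
\[
h(t)=\int e^{i\xi t}\,\widetilde h(\xi)\,d\xi
\]
with $0\le h\le1=h(0)$, where $\widetilde h\in C_c^\infty(-1,1)$ is even and nonnegative. For $1\le n\le N$ put $s_n=2^{dn}$ and $\lambda_n=s_n^{1-a}$. Take $H$ so large that $1/H\le\lambda_N/2$ and the intervals $[\lambda_n-1/H,\lambda_n+1/H]$ are disjoint. Define
\[
\varphi_n(y,u)=\eta(y/s_n)\,e^{i\lambda_n(u-\Phi(y))}\,h\big((u-\Phi(y))/H\big).
\]
These are Schwartz functions, and $\sum_n|\varphi_n|\lesssim1$ because the $s_n$ are lacunary. Writing $h$ as a Fourier integral and rescaling $w$, we find
\begin{equation}\label{Tphi}
T^*\varphi_n(z,t)=\int\widetilde h(\xi)\,e^{i(\lambda_n+\xi/H)t}\,V\big(z/s_n,\Lambda_{n,\xi}\big)\,d\xi ,
\end{equation}
where $\Lambda_{n,\xi}=(\lambda_n+\xi/H)s_n^a$ lies between $s_n/2$ and $2s_n$. Write
\[
\sum_nT^*\varphi_n=W+W',\qquad W=\sum_n\mathbf 1_{\{|z|\le c_1s_n\}}T^*\varphi_n .
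\]
By Lemma \ref{V}(2),
\[
|W'(z,t)|\lesssim\sum_{n:\,c_1s_n<|z|}(1+|z|/s_n)^{-m}\lesssim1 .
\]
The terms of $W$ have disjoint spectra in $t$. By Plancherel's theorem and Lemma \ref{V}(1),
\[
\|W\|_2^2\lesssim NH\int_{\R^m}(1+|z|)^{-2m}\,dz\lesssim NH .
\]

Choose $c_2\le c_1$ so small that $|V(z/s_n,\Lambda_{n,\xi})-I|\le|I|/2$ for $|z|\le c_2$. By Lemma \ref{V}(1), $c_2$ is independent of $n$ and $\xi$. Put
\[
f(z,t)=\mathbf 1_{\{|z|\le c_2\}}\,h(t/H)\sum_{n=1}^Ne^{-i\lambda_nt}.
\]
The exponentials are orthogonal with respect to the measure $h(t/H)\,dt$. So H\"older's inequality gives
\begin{equation}\label{fnorm}
\|f\|_p\lesssim N^{1/2}H^{1/p}.
\end{equation}
By (\ref{Tphi}) and the disjointness of the spectra,
\[
|\langle f,W\rangle|=2\pi H\,\Big|\sum_n\int_{|z|\le c_2}\int\widetilde h(\xi)^2\,V(z/s_n,\Lambda_{n,\xi})\,d\xi\,dz\Big|\gtrsim NH .
\]

Now let $f=f_0+f_1$ with $f_0,f_1\in L^2$. We may assume that $f_0$ and $Tf_0$ are integrable. Then
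\[
\langle f,W\rangle=\sum_n\langle Tf_0,\varphi_n\rangle-\langle f_0,W'\rangle+\langle f_1,W\rangle .
\]
With $\tau=(NH)^{1/2}$ we obtain
\[
\|Tf_0\|_1+\|f_0\|_1+\tau\|f_1\|_2\gtrsim NH=\tau^\theta(NH)^{1/p}\gtrsim N^{\frac1p-\frac12}\,\tau^\theta\|f\|_p ,
\]
where the last step uses (\ref{fnorm}).

For $\cM$, replace $K$ by $\nu$ in the choice of $w_0$ and $\eta$ and in the definition of $V$. Then Lemma \ref{V} still holds, and (\ref{Tphi}) is the formula for $T_n[\nu]^*\varphi_n$. The rest of the proof is unchanged, since
\[
\sum_n|\langle T_n[\nu]f_0,\varphi_n\rangle|\lesssim\|\cM f_0\|_1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{nogocor}]
Part (1), and part (2) with $n=2$, are special cases of Theorem \ref{nogo}.

For $n>2$, let $\mathcal H$ be the Hilbert transform along the curve. Take $f$, $\varphi=\sum\varphi_i$, $W$ and $W'$ from the proof above for the plane curve $(w,w^{a_2})$. Multiply each of them by $\Theta(x'/R)$, where $x'\in\R^{n-2}$ and $\Theta$ is a fixed real nonzero test function. The support of $\varphi$ is bounded in the first variable, so
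\[
\big|\mathcal H^*\big(\varphi\,\Theta(\cdot/R)\big)-(T^*\varphi)\,\Theta(\cdot/R)\big|
\]
is at most a constant times the integral of $\min\{|w|^{-1},R^{-1}(1+|w|)^{a_n-1}\}$ over an interval whose length is independent of $R$. This tends to $0$ uniformly as $R\to\infty$, and can be absorbed into the bounded term $W'$. All the estimates above then hold with $H$ replaced by $HR^{n-2}$, and the conclusion is the same.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLRW} O. Bakas, E. Latorre, D. C. Rinc\'on Mart\'inez and J. Wright, \emph{A class of multiparameter oscillatory singular integral operators: endpoint Hardy space bounds}, arXiv:1803.01046.

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation Spaces: An Introduction}, Springer, 1976.

\bibitem{CF1} S.-Y. A. Chang and R. Fefferman, \emph{A continuous version of duality of $H^1$ with $BMO$ on the bidisc}, Ann. of Math. 112 (1980).

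\bibitem{CF2} S.-Y. A. Chang and R. Fefferman, \emph{The Calder\'on--Zygmund decomposition on product domains}, Amer. J. Math. 104 (1982).

\bibitem{CF3} S.-Y. A. Chang and R. Fefferman, \emph{Some recent developments in Fourier analysis and $H^p$-theory on product domains}, Bull. Amer. Math. Soc. 12 (1985).

\bibitem{CCLLO} P. Chen, M. G. Cowling, M.-Y. Lee, J. Li and A. Ottazzi, \emph{Flag Hardy space theory on Heisenberg groups and applications}, arXiv:2102.07371.

\bibitem{Ch} M. Christ, \emph{Weak type $(1,1)$ bounds for rough operators}, Ann. of Math. 128 (1988).

\bibitem{CNSW} M. Christ, A. Nagel, E. M. Stein and S. Wainger, \emph{Singular and maximal Radon transforms: analysis and geometry}, Ann. of Math. 150 (1999).

\bibitem{CLPW} M. G. Cowling, J. Li, J. Pipher and C. Wen, \emph{Covering lemmas for multiparameter flag settings}, arXiv:2612.43291.

\bibitem{GS} D. Geller and E. M. Stein, \emph{Estimates for singular convolution operators on the Heisenberg group}, Math. Ann. 267 (1984).

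\bibitem{GuS} R. F. Gundy and E. M. Stein, \emph{$H^p$ theory for the poly-disc}, Proc. Nat. Acad. Sci. USA 76 (1979).

\bibitem{HH} Y. Han and B. Hu, \emph{Hardy space estimates for the parabolic maximal operator below $p=1$}, arXiv:2607.15427.

\bibitem{HLS} Y. Han, G. Lu and E. Sawyer, \emph{Flag Hardy spaces and Marcinkiewicz multipliers on the Heisenberg group}, Anal. PDE 7 (2014); expanded version, arXiv, August 2012.

\bibitem{Ho} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. 11 (1973).

\bibitem{JT} B. Jawerth and A. Torchinsky, \emph{A note on real interpolation of Hardy spaces in the polydisk}, Proc. Amer. Math. Soc. 96 (1986).

\bibitem{J} J.-L. Journ\'e, \emph{A covering lemma for product spaces}, Proc. Amer. Math. Soc. 96 (1986).

\bibitem{LSZ} G. Lu, J. Shen and L. Zhang, \emph{Multi-parameter Hardy spaces theory and endpoint estimates for multi-parameter singular integrals}, Mem. Amer. Math. Soc. 281 (2023), no. 1388.

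\bibitem{MRS} D. M\"uller, F. Ricci and E. M. Stein, \emph{Marcinkiewicz multipliers and multi-parameter structure on Heisenberg (-type) groups, I}, Invent. Math. 119 (1995).

\bibitem{PS} D. H. Phong and E. M. Stein, \emph{Hilbert integrals, singular integrals, and Radon transforms I}, Acta Math. 157 (1986).

\bibitem{P} J. Pipher, \emph{Journ\'e's covering lemma and its extension to higher dimensions}, Duke Math. J. 53 (1986).

\bibitem{RS1} F. Ricci and E. M. Stein, \emph{Harmonic analysis on nilpotent groups and singular integrals, I, II}, J. Funct. Anal. 73 (1987) and 78 (1988).

\bibitem{RS2} F. Ricci and E. M. Stein, \emph{Multiparameter singular integrals and maximal functions}, Ann. Inst. Fourier 42 (1992).

\bibitem{ST} A. Seeger and T. Tao, \emph{Sharp Lorentz space estimates for rough operators}, Math. Ann. 320 (2001).

\bibitem{STW} A. Seeger, T. Tao and J. Wright, \emph{Singular maximal functions and Radon transforms near $L^1$}, Amer. J. Math. 126 (2004).

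\bibitem{SW} E. M. Stein and S. Wainger, \emph{Problems in harmonic analysis related to curvature}, Bull. Amer. Math. Soc. 84 (1978).

\bibitem{W11} \emph{The Hilbert transform along the parabola fails to be of weak type $(1,1)$}, arXiv:2612.25115.

\end{thebibliography}
\end{document}
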